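\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Nrd}{Nrd}

\begin{document}

\title[Characterization of surfaces by their birational transformations]{Characterization of surfaces over fields of characteristic zero by their groups of birational transformations}
\author{Claude}
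\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which surfaces with a rational point over a field $K$ of characteristic zero can be recovered from their abstract groups of birational transformations. For conic bundles and cubic surfaces the group determines the function field. For all other birational classes it is unchanged when $K$ is replaced by $K(t)$. The main case is that of a minimal cubic surface. Its group has no algebraic subgroup of positive dimension, yet it determines both the surface and the ground field. We deduce this from a fundamental theorem of projective geometry for minimal cubic surfaces: a bijection of rational points that preserves collinearity is semilinear. The result also applies to birationally rigid complex varieties fibred in cubic surfaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All fields in this paper have characteristic zero. A \emph{surface} over a field $K$ is smooth, projective and geometrically integral, and is always assumed to have a $K$-point. We denote by $\Bir(S)$ the group of birational transformations of $S$ defined over $K$.

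Which varieties can be recovered from their symmetries, seen only as an abstract group? Liendo, Regeta and Urech showed that an affine toric surface is determined among normal affine surfaces by its automorphism group \cite{LRU}. Cantat, Regeta and Xie characterized affine space in this way \cite{CRX}. On the birational side, $\Bir(X)$ detects whether a complex variety $X$ is rational \cite{Can14,RUvS}. It determines $X$, up to birational maps and automorphisms of $\C$, when $X$ is ruled, and it never does so when $X$ is not uniruled \cite{CERUvS}.

These characterizations work over uncountable algebraically closed fields, and they recognize algebraic subgroups inside the abstract group. They leave open the varieties that are uniruled but not ruled. Over non-closed fields such varieties already occur in dimension two. Our first result settles the question there.

\begin{thm}\label{main}
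Let $S$ be a surface over $K$.
\begin{enumerate}[(a)]
\item Assume that $S$ is birational to a conic bundle or to a cubic surface. If $S'$ is a surface over a field $K'$ such that $\Bir(S)$ and $\Bir(S')$ are isomorphic as groups, then the fields $K(S)$ and $K'(S')$ are isomorphic.
\item In all other cases, $\Bir(S)$ is isomorphic to $\Bir(S_{K(t)})$.
\end{enumerate}
\end{thm}

If $K$ is finitely generated over $\Q$ or over an algebraically closed field, then $K(S)$ and $K(t)(S)$ are distinguished by their transcendence degrees. For such $K$, the hypothesis of (a) is thus necessary and sufficient for $\Bir(S)$ to determine $K(S)$.

The group of a conic bundle need not determine $K$ (Example~\ref{ex-field}). The situation is better for \emph{minimal} cubic surfaces, i.e.\ those of Picard rank one over $K$. For a field isomorphism $\tau\colon K\to K'$, let $S^\tau$ denote the base change of $S$.

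\begin{thm}\label{cubic}
Let $S$ be a minimal cubic surface over $K$ and let $S'$ be any surface over $K'$. If $\Bir(S)$ and $\Bir(S')$ are isomorphic as groups, then there is an isomorphism $\tau\colon K\to K'$ such that $S'$ is birational to $S^\tau$. If $S'$ is itself a minimal cubic surface, then $S'\simeq S^\tau$.
\end{thm}

This is the heart of the paper. A minimal cubic surface is birationally rigid, its group has no algebraic subgroup of positive dimension, and over a number field this group is countable. So the methods mentioned above have nothing to work with. For instance, the groups of the surfaces $x^3+y^3+z^3=aw^3$ over $\Q$, with $a$ prime, turn out to be pairwise non-isomorphic (Example~\ref{ex-diag}). Taking for $K$ a function field gives a result in every dimension.

\begin{cor}\label{complex}
For $i=1,2$, let $X_i\to B_i$ be a dominant morphism of complex varieties whose generic fibre $S_i$ is a minimal cubic surface with a rational point, and assume that $\Bir(X_i)=\Bir(S_i)$. If $\Bir(X_1)\simeq\Bir(X_2)$, then $X_2$ is birational to $X_1^\tau$ for an automorphism $\tau$ of $\C$.
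\end{cor}

The equality $\Bir(X_i)=\Bir(S_i)$ holds if $B_i$ is not uniruled and $\Bir(B_i)$ is trivial. All the hypotheses hold for general hypersurfaces of bidegree $(m,3)$ in $\p^1\times\p^3$ with $m\geq3$, which are rationally connected and birationally rigid \cite{Pu}. Note that the corollary compares these varieties only with each other.

Theorem~\ref{cubic} rests on the following statement, which involves no groups. For a minimal cubic surface $S$, let $P(S)$ be the set of $K$-points that lie on none of the $27$ lines. It omits only finitely many points of $S(K)$.

\begin{thm}\label{collin}
Let $S\subset\p^3_K$ and $S'\subset\p^3_{K'}$ be minimal cubic surfaces. Let $\theta\colon P(S)\to P(S')$ be a bijection such that three distinct points are collinear if and only if their images are. Then $\theta$ is induced by an isomorphism $\tau\colon K\to K'$ and a projective isomorphism $S^\tau\to S'$.
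\end{thm}

The closest earlier results are those of Manin and Kanevsky. Manin reconstructed $K$ and $S$ from collinearity \emph{and coplanarity}, under general position assumptions that may require a finite extension of $K$ \cite{Ma10}. We borrow from him the idea of comparing two tangent plane sections through a pencil of planes. Kanevsky showed that an abstract collinearity relation can sometimes be recovered from the reflection group it defines \cite{Ka83} (see \cite[Section~2]{KM}). Proposition~\ref{recover} is a statement of this kind for the whole group $\Bir(S)$.

There are two main new ideas. First, coplanarity can be read off from a configuration of fifteen points and their collinearities (Lemma~\ref{coplanar}). Second, two tangent plane sections give two lines in the projective plane of involutions of $\PGL_2(K)$, and these lines determine $K$ (Proposition~\ref{twolines}). Conic bundles are treated by more standard means: as in \cite{LRU}, we use the degree growth of birational maps.

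\section{Birational transformations of surfaces and conics}

In this section we recall the structure theory of surfaces and prove a rigidity statement for subgroups of $\PGL_2$. \emph{Almost all} always means all but finitely many.

\subsection{Minimal models}\label{models}
We refer to \cite{Ma66,Isk} for the following facts. A geometrically rational surface with $K_S^2\geq5$ is rational over $K$, since it has a $K$-point. Every surface is birational over $K$ to a surface $S$ of one of the following kinds.
\begin{enumerate}[(1)]
\item A minimal surface that is not geometrically ruled. Then $\Bir(S)=\Aut(S)$, and the identity component $\Aut^\circ$ of the automorphism scheme is an abelian variety. The group $\Aut^\circ(K)$ has finite index in the kernel of the action on the geometric N\'eron--Severi lattice.
\item A del Pezzo surface of degree $1$ and Picard rank one. Then $\Bir(S)=\Aut(S)$ is finite.
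\item A del Pezzo surface of degree $2$ and Picard rank one. Then
\[\Bir(S)\simeq\big(\ast_{p\in U(K)}\Z/2\Z\big)\rtimes\Aut(S),\]
where $U\subset S$ is the open set of points whose blow-up is del Pezzo, and the finite group $\Aut(S)$ permutes the factors.
\item A minimal cubic surface.
\item A \emph{conic bundle} $\pi\colon S\to C$, i.e.\ a morphism to a curve whose generic fibre is a smooth conic.
\end{enumerate}
A cubic surface that is not minimal is birational to a conic bundle.

\subsection{Degree growth}\label{growth}
Let $S$ be geometrically rational. An element of $\Bir(S)$ is \emph{elliptic}, a \emph{Jonqui\`eres twist}, a \emph{Halphen twist} or \emph{loxodromic}, according to whether the degrees of its iterates are bounded or grow linearly, quadratically or exponentially \cite{DF}. We use the following results.
\begin{enumerate}[(D1)]
\item A Jonqui\`eres twist preserves a unique fibration, whose fibres have genus zero \cite{DF}. By uniqueness, this fibration is defined over $K$.
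\item The centralizer of a loxodromic element is virtually cyclic \cite[Corollary~4.7]{BC}. That of a Halphen twist is virtually abelian of rank at most $8$ \cite{Giz,Can11}.
\item A subgroup that contains a Jonqui\`eres twist and no loxodromic element preserves the fibration of this twist \cite{Can11}.
\item An elliptic element is an automorphism of some smooth projective model over $K$ \cite{LU}, and a positive power of it lies in $\Aut^\circ$.
\item An element of infinite order that is conjugate to all its positive powers is conjugate over $\bar K$ to $(x,y)\mapsto(x,y+1)$ \cite[Theorem~E]{BD}.
\end{enumerate}

\subsection{Involutions of a conic}
Let $Q$ be a smooth conic over a field $F$, let $D$ be its quaternion algebra, and let $D_0\subset D$ be the subspace of trace zero. Then $\Aut(Q)=D^*/F^*$, and $Q$ is the conic $\Nrd=0$ in the plane $\p(D_0)$. The involutions of $\Aut(Q)$ are the $F$-points of $\p(D_0)\setminus Q$, and they generate $\Aut(Q)$. On $D_0$, the form $\Trd(abc)$ is alternating and non-zero, and $ab+ba=\Trd(ab)$. This gives the following classical lemma (compare \cite{Ba}).

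\begin{lem}\label{three}
Three involutions are collinear in $\p(D_0)$ if and only if their product is an involution. Two distinct involutions commute if and only if each lies on the polar line of the other with respect to $Q$.
\end{lem}

By the theorem of Schreier and van der Waerden, every isomorphism $\PGL_2(K)\to\PGL_2(K')$ is induced by a semilinear bijection $\p^1(K)\to\p^1(K')$ (see \cite[Chapter~IV]{Di}). The next lemma is also known (compare \cite{We}).

\begin{lem}\label{conics}
Let $Q$ and $Q'$ be conics over $F$ and $F'$. If $\Aut(Q)\simeq\Aut(Q')$, then $Q'\simeq Q^\tau$ for an isomorphism $\tau\colon F\to F'$.
\end{lem}
\begin{proof}
The conic $Q$ has an $F$-point if and only if $\Aut(Q)$ contains a non-trivial unipotent element, i.e.\ an element of infinite order conjugate to its square. So either both conics have a point or neither has one. In the first case we apply the theorem just quoted. In the second case, Lemma~\ref{three} gives a collineation between two projective planes that respects the polarities. It is semilinear by the fundamental theorem of projective geometry, and it maps $Q$ to $Q'$.
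\end{proof}

A \emph{near-bijection} between two infinite sets is a bijection between cofinite subsets. We identify two near-bijections if they agree almost everywhere. They can then be composed, and $\PGL_2(K)$ embeds in the group of near-bijections of $\p^1(K)$.

\begin{lem}\label{near}
A near-bijection $\eta$ from $\p^1(K)$ to $\p^1(K')$ that conjugates $\PGL_2(K)$ onto $\PGL_2(K')$ is semilinear.
\end{lem}
\begin{proof}
After composing with a semilinear map, we may assume that $K=K'$ and that $\eta$ commutes with $\PGL_2(K)$. Put $d(y)=\eta(y)-y$. Then $d(2y)=2d(y)$ for almost all $y$. For each $a\in K$, we also have $d(y+a)=d(y)$ for almost all $y$.

Fix $x\in K$. For all large integers $n$, the value $d(x+n)$ is a constant $c$, and $2c=d(2x+2n)=d(x+2n)=c$. So $c=0$, and the same holds for $n\to-\infty$. Let $Z$ be the finite set where the identity $d(y+1)=d(y)$ fails or is undefined. If $d(x)\neq0$, then $Z$ meets both $x+\Z_{\geq0}$ and $x+\Z_{<0}$. This happens for only finitely many $x$.
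\end{proof}

We view the involutions of $\PGL_2(K)$ as points of the plane $\p(\mathfrak{sl}_2)$.

\begin{prop}\label{twolines}
Let $\psi\colon\Gamma\to\Gamma'$ be an isomorphism between subgroups of $\PGL_2(K)$ and $\PGL_2(K')$. Let $L$ and $M$ be distinct lines of $\p(\mathfrak{sl}_2)$ over $K$ whose intersection point is an involution. Assume that almost all $K$-points of $L$ and $M$ lie in $\Gamma$, and that $\psi$ induces near-bijections $L(K)\to L'(K')$ and $M(K)\to M'(K')$ for some lines $L'$ and $M'$. Then the near-bijection $L(K)\to L'(K')$ is semilinear.
\end{prop}
\begin{proof}
Let $\sigma=L\cap M$. Conjugation by an involution $\gamma\in L$ preserves $L$. The rational map $\gamma\mapsto\gamma\sigma\gamma$ from $L$ to itself is not constant, since $L$ is not the polar line of $\sigma$. Hence there are three $\Gamma$-conjugates $M_1,M_2,M_3$ of $M$ that meet $L$ in distinct points $a_1,a_2,a_3$. The map $\psi$ induces near-bijections from the $M_i$ to lines $M_i'$, and it preserves collinearity in both directions by Lemma~\ref{three}. Put $a_i'=L'\cap M_i'$.

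Fix $i\neq j$. For $z\in M_j(K)$ outside $L\cup M_i$, let $\mathrm{pr}_z\colon L\to M_i$ be the projection from $z$. For almost all $z$ we have $\psi\circ\mathrm{pr}_z=\mathrm{pr}_{\psi(z)}\circ\psi$ as near-bijections. When $z$ and $w$ run through a cofinite subset of $M_j(K)$, the maps $\mathrm{pr}_w^{-1}\mathrm{pr}_z$ run through the whole group $T_{ij}\simeq K^*$ of automorphisms of $L$ fixing $a_i$ and $a_j$. On $L'$, the same construction gives the analogous group $T_{ij}'$ if $a_i'\neq a_j'$, and a unipotent group otherwise. The second case is impossible, since $T_{ij}$ has an element of order two.

So $\psi|_L$ conjugates each $T_{ij}$ onto $T'_{ij}$. The groups $T_{12}$ and $T_{13}$ generate the stabilizer of $a_1$, which is a maximal subgroup of $\Aut(L)$ and does not contain $T_{23}$. Thus the $T_{ij}$ generate $\Aut(L)$, and likewise the $T'_{ij}$ generate $\Aut(L')$. We conclude by Lemma~\ref{near}.
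\end{proof}

\section{Involutions of minimal cubic surfaces}

In this section $S$ is a minimal cubic surface, $G=\Bir(S)$, $A=\Aut(S)$ and $P=P(S)$. Our goal is to recover $P$ and its collinear triples from $G$.

\subsection{Secants}
The Picard group of $S$ is generated by a plane section. So no line of $S$ is defined over $K$, and a plane section over $K$ is either geometrically integral or a union of three conjugate lines. A point of $S(K)\setminus P$ lies on at least two lines, so there are at most $135$ such points. The set $S(K)$ is Zariski dense \cite{Ko}, hence so is $P$.

A \emph{secant} is a set of three distinct collinear points of $P$. Two distinct secants share at most one point. For a secant $\ell$, we denote by $\Lambda_\ell\simeq\p^1$ the pencil of planes containing $\ell$ and by $f_\ell\colon S\dashrightarrow\Lambda_\ell$ the projection. Its general fibre is a smooth plane cubic.

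For $p\in P$, the \emph{Geiser involution} $t_p\in G$ sends a general point $x$ to the third point of $S$ on the line $px$. For all $q\in P$ in a dense open subset of $S$, the set $\{p,q,t_p(q)\}$ is a secant. In particular, $p$ lies on a secant whose other two points belong to any prescribed dense open set.

\begin{lem}\label{linear}
Let $g\colon S\dashrightarrow S'$ be a birational map between minimal cubic surfaces over $K$. Let $\ell'$ be a secant of $S'$ such that $g$ contracts no curve to a point of $\ell'$. If $f_{\ell'}\circ g=\mu\circ f_\ell$ for a secant $\ell$ and an isomorphism $\mu$, then $g$ is a projective isomorphism.
\end{lem}
\begin{proof}
The map $g$ is given by four sections of a line bundle $\mathcal L$ that vanish on no common curve. The two linear combinations that define $f_{\ell'}\circ g$ vanish on no common curve either. The same is true for the two linear forms that define $\mu\circ f_\ell$. Hence $\mathcal L\simeq\mathcal O_S(1)$.
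\end{proof}

\subsection{The structure of the group}

\begin{thm}[{Manin \cite[Chapter~V]{Ma86}; see also \cite[Theorem~1.3]{KM}}]\label{manin}
We have $G=N\rtimes A$ and $N=B\ast R$, where
\[B=\big\langle\, t_p,\ p\in P\ \big|\ t_p^2=1,\ (t_pt_qt_r)^2=1\text{ for every secant }\{p,q,r\}\,\big\rangle\]
and $R$ is a free product of groups of order two, generated by the Bertini involutions centred at points of degree two. The finite group $A$ permutes the generators of $B$ and of $R$ through its action on $S$.
\end{thm}

The abelianization $N^{ab}$ is therefore an $\mathbb F_2$-vector space having the generators as a basis. For a secant $\ell=\{p,q,r\}$ put $s_\ell=t_pt_qt_r$. The conjugacy class of this involution does not depend on the ordering of $\ell$.

We call a point of $P$ or a secant \emph{asymmetric} if its stabilizer in $A$ is trivial. Fix $p\in P$. For $q\in P$ in a dense open set, the points $q$ and $t_p(q)$ and the secant $\{p,q,t_p(q)\}$ are asymmetric. Indeed, for $\alpha\in A\setminus\{1\}$, the condition $\alpha(q)\in\{p,q,t_p(q)\}$ fails on a dense open set. We call an involution of $G$ \emph{isolated} if its centralizer has order two.

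Part (a) of the next lemma goes back to Kanevsky \cite{Ka77} (see also \cite{Pr}).

\begin{lem}\label{cat}
\begin{enumerate}[(a)]
\item A non-trivial element of finite order of $N$ is conjugate in $N$ to some $t_p$, to some $s_\ell$, or to a generator of $R$.
\item An isolated involution outside $N$ is conjugate to an element of $A$.
\item If $p$ is asymmetric, then $t_p$ is isolated. If $\ell$ is asymmetric, then $s_\ell$ is isolated.
\item For every secant $\{p,q,r\}$, the elements $t_pt_q$ and $t_pt_r$ generate a group isomorphic to $\Z^2$, of index two in $\langle t_p,t_q,t_r\rangle$.
\item The group $G$ does not contain $\Z^3$.
\end{enumerate}
\end{lem}
\begin{proof}
Take the Cayley graph of $N$, with one edge $\{n,ns\}$ for each $n\in N$ and each generator $s$. Attach one regular Euclidean hexagon to each cycle labelled $pqrpqr$, where $\{p,q,r\}$ is a secant. The resulting complex is simply connected by Theorem~\ref{manin}. Two points lie on at most one secant, so the links of the vertices are graphs without loops or multiple edges. All angles equal $2\pi/3$, hence the complex is CAT(0) \cite[II.5]{BH}. It is complete, as its cells have finitely many shapes. The group $G$ acts on it, and the vertex stabilizers are the conjugates of $A$.

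The group $N$ preserves the labels and acts freely on the vertices. So the stabilizer in $N$ of an edge is generated by a conjugate of a generator. The stabilizer in $N$ of a hexagon is generated by a conjugate of some $s_\ell$, which acts as a half-turn. An element of finite order fixes a point \cite[II.2.8]{BH} and thus stabilizes a cell. This proves (a). An involution outside $N$ that stabilizes an edge or a hexagon commutes with the involution of $N$ stabilizing this cell. This proves (b).

The centre of the cell stabilized by $t_p$ or $s_\ell$ is an isolated fixed point, since no element of $N$ reflects a hexagon. Fixed sets are convex, so it is the only fixed point. The centralizer therefore stabilizes this cell, and its image in $A$ stabilizes $p$ or $\ell$. This proves (c).

By the relations, $t_pt_q$ and $t_pt_r$ generate an abelian subgroup of index two in $\langle t_p,t_q,t_r\rangle$. Its image in $N^{ab}$ is isomorphic to $\mathbb F_2^2$ and consists of vectors of even weight. By (a), it is torsion-free, and (d) follows. Finally, the action is proper and by semisimple isometries \cite{Br} on a two-dimensional complex. So (e) follows from the flat torus theorem \cite[II.7.1]{BH}.
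\end{proof}

For a secant $\ell=\{p,q,r\}$, the map $t_pt_q$ acts on the generic fibre of $f_\ell$ as the translation by $q-p$. By (d), this translation has infinite order.

\begin{lem}\label{notaut}
The group $G$ is not isomorphic to $\Bir(S')$ for a surface $S'$ that is not geometrically ruled.
\end{lem}
\begin{proof}
We first show that an abelian normal subgroup $M\subset G$ is trivial. Let $g\in M$. Choose an asymmetric secant $\ell=\{p,q,r\}$ made of asymmetric points to which $g$ contracts no curve. The involution $t_p$ is isolated and not central, so it is not in $M$. As $g\,t_pgt_p\in M$ commutes with $t_p$, we get $t_pgt_p=g^{-1}$. The same holds for $t_q$. Hence $g$ commutes with $t_pt_q$ and preserves its field of invariants, which is the function field of $\Lambda_\ell$. By Lemma~\ref{linear}, $g$ is an element of $A$ that stabilizes $\ell$. So $g=1$.

Assume that $G\simeq\Bir(S')$. By Section~\ref{models}(1) and the above, $G$ acts on the N\'eron--Severi lattice with finite kernel. So it acts properly discontinuously on the associated finite-dimensional hyperbolic space. Choose an infinite sequence of distinct points $p_i\in P$, any two of which lie on a secant. Let $Z_i$ be the fixed set of $t_{p_i}$ in the closed ball model.

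By Lemma~\ref{cat}(d), any two of the $t_{p_i}$ lie in a group that is virtually $\Z^2$, and such a discrete group fixes a boundary point. So the $Z_i$ meet pairwise. They are closures of totally geodesic subspaces, and these subspaces leave every compact set by proper discontinuity. Hence a subsequence of the $Z_i$ shrinks to a boundary point $\xi$, which then lies in every $Z_i$. The group generated by the $t_{p_i}$ is discrete and fixes $\xi$, so it is finitely generated. This is absurd, since its image in $N^{ab}$ is infinite.
\end{proof}

\subsection{Recovering the secants}
Let $H$ be the normal closure of $B$ in $G$. It is the kernel of $N\to R$, hence the free product of the groups $\rho B\rho^{-1}$ for $\rho\in R$. We call an isolated involution $g$ \emph{dependent} if its image in $G^{ab}$ is a sum of images of isolated involutions that are not conjugate to $g$.

\begin{lem}\label{char}
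The group $H$ is generated by the dependent involutions of $G$.
\end{lem}
\begin{proof}
Let $g$ be an isolated involution outside $H$. By Lemma~\ref{cat}, we may assume that $g$ is a generator of $R$ or lies in $A$. In the first case, consider the character $G\to\Z/2\Z$ that is non-trivial on the generators in the $A$-orbit of $g$, and trivial on all other generators and on $A$. In the second case, $\langle g\rangle$ is its own normalizer in $A$, so it is a Sylow $2$-subgroup. Then all involutions of $A$ are conjugate, and we consider the sign of the regular representation of $A=G/N$. In both cases the character is non-trivial on $g$ and trivial on every isolated involution not conjugate to $g$. So $g$ is not dependent.

Every $t_p$ is a product $s_\ell t_rt_q$ of three isolated involutions, where $\ell=\{p,q,r\}$ and $q,r$ can be chosen outside any given finite set. So $H$ is generated by isolated involutions. Moreover, looking at $N^{ab}$, we see that the three factors can be chosen outside any given conjugacy class. Hence every isolated involution in $H$ is dependent.
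\end{proof}

\begin{prop}\label{recover}
Let $S$ and $S'$ be minimal cubic surfaces over $K$ and $K'$. If $\Bir(S)\simeq\Bir(S')$, then there is a bijection $P(S)\to P(S')$ that induces a bijection between the sets of secants.
\end{prop}
\begin{proof}
We use primes for the objects attached to $S'$. By Lemma~\ref{char}, we have $H\simeq H'$. Identify $B^{ab}$ with the group of finite subsets of $P$ under symmetric difference, and let $W\subset B^{ab}$ be the set of all points and all secants. Then $H^{ab}$ is a direct sum of copies of $B^{ab}$. By Lemma~\ref{cat}(a), the images of the involutions of $H$ form the union of the corresponding copies of $W$.

Call a set of four distinct elements of this union a \emph{block} if their sum is zero. No non-empty set of at most three elements of $W$ has sum zero, so each block lies in one copy of $W$. A sum of two distinct secants has at least four points, and a sum of three distinct secants has at least three points. So there are only two kinds of blocks:
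\begin{itemize}
\item a secant together with its three points;
\item four secants, any two of which meet and no three of which have a common point.
\end{itemize}
Call two elements \emph{adjacent} if they lie in a common block. Each point is adjacent to all points of $P$ in a dense open set, so the graph on $W$ is connected. Our isomorphism therefore induces a bijection $\lambda\colon W\to W'$ that preserves blocks in both directions.

Suppose that $\lambda(p)$ is a secant for some $p\in P$. For all $q\in P$ in a dense open set, $q$ is adjacent to $p$ and $\lambda(q)$ is not a point of $\lambda(p)$. Then $\lambda(q)$ is a secant that meets $\lambda(p)$. So there are four points $q_1,\dots,q_4$ whose images are secants through the same point $z$. For all $q\in P$ in a smaller dense open set $U$, the secant $\lambda(q)$ meets each $\lambda(q_i)$. Since it has only three points, it contains $z$. Now take a secant contained in $U$. Its block is mapped to a block with three secants through $z$, which is impossible.

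Hence $\lambda(P)\subset P'$, and equality holds by symmetry. Three distinct points form a secant if and only if they lie in a block, so $\lambda|_P$ is the required bijection.
\end{proof}

\section{Collineations of cubic surfaces}

In this section we prove Theorem~\ref{collin}. We fix $\theta\colon P\to P'$ as in its statement, and write $x'=\theta(x)$ and $\ell'=\theta(\ell)$.

\subsection{Plane sections}
We say that a secant is \emph{regular} if the equations of the tangent planes at its three points are linearly independent.

\begin{lem}\label{regular}
A point $p\in P$ lies on at most nine secants that are not regular.
\end{lem}
\begin{proof}
Take $p=(1:0:0:0)$ and write the equation of $S$ as $\Phi=x_0^2x_1+x_0Q+C$, where $Q$ and $C$ are forms in $x_1,x_2,x_3$. As $p$ lies on no line, its blow-up is a del Pezzo surface of degree two. So the branch curve $\Delta=Q^2-4x_1C=0$ of the projection from $p$ is a smooth quartic.

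The other points of a secant through $p$ are of the form $(u,y)$ and $(v,y)$, with $y=(y_1,y_2,y_3)$, $y_1\neq0$, $u\neq v$ and $u+v=-Q(y)/y_1$. The derivative $\partial_0\Phi$ takes the opposite non-zero values $\pm(u-v)y_1$ at these points, while $d\Phi_p=dx_1$. If the secant is not regular, then $d\Phi_{(u,y)}+d\Phi_{(v,y)}$ is therefore a multiple of $dx_1$. This means that $(u+v)\partial_iQ(y)+2\partial_iC(y)=0$ for $i=2,3$, i.e.\ that $\partial_2\Delta(y)=\partial_3\Delta(y)=0$. These two cubics have no common component, since such a component would meet $\partial_1\Delta=0$ in a singular point of the quartic. We conclude by B\'ezout's theorem.
\end{proof}

\begin{lem}\label{coplanar}
Let $\ell=\{a_1,a_2,a_3\}$ be a regular secant and let $m=\{b_1,b_2,b_3\}$ be a secant. Assume that for all $i,j$ there is a secant $\{a_i,b_j,c_{ij}\}$, and that $c_{1\sigma(1)},c_{2\sigma(2)},c_{3\sigma(3)}$ are collinear for every permutation $\sigma$. Then $\ell$ and $m$ are coplanar.
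\end{lem}
\begin{proof}
Suppose not. Represent the points by vectors of $K^4$ such that $\sum a_i=\sum b_j=0$. Then $K^4$ is the direct sum of the span of the $a_i$ and the span of the $b_j$. If $\Phi$ is the equation of $S$, then
\[\Phi(ua_i+vb_j)=u^2v\,d\Phi_{a_i}(b_j)+uv^2\,d\Phi_{b_j}(a_i).\]
Both coefficients are non-zero, since $a_i$ and $b_j$ lie on a secant. Hence
\[c_{ij}=a_i-\rho_{ij}b_j,\qquad\text{where}\quad\rho_{ij}=d\Phi_{a_i}(b_j)/d\Phi_{b_j}(a_i).\]
Projecting to the span of the $a_i$, we see that a linear relation between the $c_{i\sigma(i)}$ has three equal coefficients. Projecting to the span of the $b_j$ then gives $\rho_{1\sigma(1)}=\rho_{2\sigma(2)}=\rho_{3\sigma(3)}$. As this holds for every $\sigma$, all the $\rho_{ij}$ have the same value $\rho$. Therefore
\[\sum_i d\Phi_{a_i}(b_j)=\rho\, d\Phi_{b_j}(a_1+a_2+a_3)=0\qquad(j=1,2,3).\]
The linear form $\sum_id\Phi_{a_i}$ also vanishes on the span of the $a_i$. Indeed, $\Phi(ua_1+va_2)$ is a multiple of $uv(u-v)$, whose gradients at $(1,0)$, $(0,1)$ and $(-1,-1)$ are $(0,1)$, $(-1,0)$ and $(1,-1)$. So $\sum_id\Phi_{a_i}=0$, contradicting the regularity of $\ell$.
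\end{proof}

For a geometrically integral plane section $E$ over $K$, let $E^\circ$ be the set of points of $P$ at which $E$ is smooth.

\begin{lem}\label{planes}
There is an absolute constant $n_0$ such that $\theta(E^\circ)$ lies in a plane whenever $E^\circ$ has at least $n_0$ points.
\end{lem}
\begin{proof}
In this proof, \emph{few} means at most an absolute constant, and $n_0$ is chosen large compared with the constants that occur. The smooth $K$-points of $E$ form an abelian group, in which $x,y,z$ are cut out by a line if and only if $x+y+z$ equals a fixed element $\kappa$. An equation $2x=c$ has at most four solutions, and few elements of the group lie outside $P$.

Fix $a_1\in E^\circ$. All but few points of $E^\circ$ lie on a secant with $a_1$. By Lemma~\ref{regular} applied to $S'$, we can choose a secant $\ell=\{a_1,a_2,a_3\}\subset E^\circ$ such that $\ell'$ is regular. For $b_1,b_2\in E^\circ$, put
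\[b_3=\kappa-b_1-b_2,\qquad c_{ij}=\kappa-a_i-b_j.\]
Then $c_{1\sigma(1)}+c_{2\sigma(2)}+c_{3\sigma(3)}=\kappa$ for every permutation $\sigma$.

Call $(b_1,b_2)$ admissible if the fifteen points $a_i,b_j,c_{ij}$ are distinct and lie in $P$. We always have $a_i\neq a_k$ and $c_{ij}\neq c_{kj}$ for $i\neq k$. Hence a pair that is not admissible satisfies one of few equations $k_1b_1+k_2b_2=c$ with $|k_1|,|k_2|\leq2$ and $(k_1,k_2)\neq(0,0)$. So we can fix $b_1$ such that $(b_1,b_2)$ is admissible for all but few $b_2$.

For an admissible pair, the images of the fifteen points satisfy the hypotheses of Lemma~\ref{coplanar} on $S'$. So $b_2'$ lies in the plane $\Pi'$ spanned by $\ell'$ and $b_1'$. Thus all but few points of $E^\circ$ are mapped into $\Pi'$. Each remaining point lies on a secant with two of these, so it is mapped into $\Pi'$ as well.
\end{proof}

For $p\in P$, let $C_p$ be the section of $S$ by the tangent plane at $p$. It is a geometrically integral cubic with a double point at $p$. Its normalization is $\p^1_K$, parametrized by the tangent lines to $S$ at $p$.

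\begin{lem}\label{tangent}
We have $\theta(C_p^\circ)=C_{p'}^\circ$ for every $p\in P$.
\end{lem}
\begin{proof}
By Lemma~\ref{planes}, the infinite set $\theta(C_p^\circ)$ lies in a plane section $E'$ over $K'$, which must be geometrically integral. No point $x\in C_p^\circ$ lies on a secant with $p$, so $x'$ lies on no secant with $p'$. For almost all such $x$, the line $p'x'$ avoids $S'(K')\setminus P'$, and is therefore tangent to $S'$ at $p'$ or at $x'$. In the second case, $x'$ lies on the ramification curve of the projection from $p'$. This curve is irreducible of geometric genus three, so it meets $E'$ in a finite set. Hence $E'=C_{p'}$. This gives one inclusion, and the other follows by symmetry.
\end{proof}

\subsection{The ground field}
Let $\ell$ be a secant and let $p\in\ell$. The line spanned by $\ell$ is transversal to $S$ at $p$. So $f_\ell$ identifies the normalization of $C_p$ with $\Lambda_\ell$.

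\begin{lem}\label{pencil}
For every secant $\ell$ there is a near-bijection $\theta_\ell\colon\Lambda_\ell(K)\to\Lambda_{\ell'}(K')$ such that $f_{\ell'}(x')=\theta_\ell(f_\ell(x))$ for all $x\in P$ outside finitely many planes of $\Lambda_\ell$. In particular, for each $p\in\ell$, it corresponds to $\theta\colon C_p^\circ\to C_{p'}^\circ$ under the above identifications.
\end{lem}
\begin{proof}
Let $\ell=\{p,q,r\}$, and define $\theta_\ell$ by means of $\theta\colon C_p^\circ\to C^\circ_{p'}$. The class $q-p$ has infinite order on the generic fibre of $f_\ell$. So for each $n\geq1$, it is killed by $n$ on only finitely many smooth fibres. Hence, for almost all $\Pi\in\Lambda_\ell(K)$, the section $E=S\cap\Pi$ is smooth, $E^\circ$ has at least $n_0$ points, and $E^\circ$ contains a point $x$ of $C_p^\circ$. By Lemma~\ref{planes}, $\theta(E^\circ)$ lies in the plane spanned by $\ell'$ and $x'$, which is $\theta_\ell(\Pi)$.
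\end{proof}

\begin{lem}\label{semilinear}
There is an isomorphism $\tau\colon K\to K'$ such that every $\theta_\ell$ is $\tau$-semilinear.
\end{lem}
\begin{proof}
Fix $p\in P$. An \emph{asymptotic line} at a point of $S$ is a line over $\bar K$ that meets $S$ there with multiplicity at least three. At $p$ these are the one or two tangent lines to the branches of $C_p$. A general plane through such a line cuts $S$ in a smooth cubic, which has only nine flexes. So for $q$ in a dense open set, no plane contains both an asymptotic line at $p$ and an asymptotic line at $q$. Choose a secant $\ell=\{p,q,r\}$ with this property. Identify the normalizations of $C_p$ and $C_q$ with $\Lambda_\ell\simeq\p^1$. The preimages $D_p,D_q\subset\p^1(\bar K)$ of their double points are then disjoint.

The projection of $C_p$ from a smooth point $x$ defines an involution $\sigma^p_x$ of $\p^1$. In a suitable coordinate over $\bar K$, collinearity on $C_p$ reads $xyz=1$ if $p$ is a node and $x+y+z=0$ if $p$ is a cusp. Accordingly,
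\[\sigma^p_x=\begin{pmatrix}0&1\\x&0\end{pmatrix}\qquad\text{or}\qquad\sigma^p_x=\begin{pmatrix}-1&-x\\0&1\end{pmatrix}.\]
Thus $x\mapsto\sigma^p_x$ extends to an isomorphism, defined over $K$, from $\p^1$ onto a line $L_p\subset\p(\mathfrak{sl}_2)$. The singular matrices in $L_p$ are the nilpotent matrices with kernel in $D_p$. In the same way, $C_q$ gives a line $L_q$. As $D_p\cap D_q=\emptyset$, the lines $L_p$ and $L_q$ are distinct and meet in an involution.

Let $x\in C_p^\circ$. For almost all $y\in C_p^\circ$, the set $\{x,y,\sigma^p_x(y)\}$ is a secant. So $\theta_\ell$ conjugates $\sigma^p_x$ to $\sigma^{p'}_{x'}$. By Lemma~\ref{pencil}, the same holds with $q$ in place of $p$. Let $\Gamma\subset\PGL_2(K)$ be generated by these two families of involutions. Conjugation by $\theta_\ell$ is an isomorphism from $\Gamma$ onto a subgroup of $\PGL_2(K')$, and it satisfies the hypotheses of Proposition~\ref{twolines}. It follows that $\theta\colon C_p^\circ\to C_{p'}^\circ$ is, as a near-bijection, semilinear with respect to an isomorphism $\tau_p\colon K\to K'$.

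Now let $\ell$ be any secant. By Lemma~\ref{pencil}, $\theta_\ell$ is $\tau_p$-semilinear for each $p\in\ell$. So $\tau_p=\tau_q$ whenever $p$ and $q$ lie on a secant. Any two points of $P$ lie on secants with a common third point, hence $\tau_p$ does not depend on $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{collin}]
Replacing $S$ by $S^\tau$, we may assume that $K=K'$ and that every $\theta_\ell$ is a projective isomorphism. Choose three non-collinear points of $P$, any two of which lie on a secant. Their images have the same property. In suitable affine coordinates on the two ambient spaces, the projections from the three sides of these triangles are the coordinate functions. By Lemma~\ref{pencil}, there is a dense open set $U\subset S$ such that $\theta$ is given on $P\cap U$ by
\[(x_1,x_2,x_3)\mapsto(\mu_1(x_1),\mu_2(x_2),\mu_3(x_3)),\qquad\mu_i\in\PGL_2(K).\]
As $P$ is dense, this formula defines a birational map $g\colon S\dashrightarrow S'$, and $f_{\ell'}\circ g=\theta_\ell\circ f_\ell$ for every secant $\ell$. We can choose $\ell'$ away from the finitely many points to which $g$ contracts curves. Then Lemma~\ref{linear} shows that $g$ is a projective isomorphism. Finally, every $x\in P$ lies on a secant whose other two points are in $U$, so $\theta(x)=g(x)$.
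\end{proof}

\section{Conic bundles}

In this section $S$ and $S'$ are birational to conic bundles, and $\varphi\colon\Bir(S)\to\Bir(S')$ is an isomorphism of groups.

Let $\pi\colon S\dashrightarrow C$ be a conic bundle structure, with generic fibre $Q$ over $F=K(C)$. Let $J_\pi\subset\Bir(S)$ be the stabilizer of the subfield $F\subset K(S)$, and let $N_\pi=\Aut(Q)$ be the kernel of its action on $F$. The group $N_\pi$ is Zariski dense in $\PGL_2(\bar F)$. For $g\in N_\pi$ put $\beta(g)=\Trd(g)^2/\Nrd(g)\in F$.

The centralizer in $N_\pi$ of an element of infinite order is the additive group of $F$ if the element is unipotent. Otherwise it is $L^*/F^*$ for a quadratic \'etale $F$-algebra $L$. Both groups are abelian of infinite rank, the second because infinitely many places of $F$ split in $L$. Writing $L=F[\sqrt d]$, we have $\beta(a+\sqrt d)=4a^2/(a^2-d)$, so $L^*/F^*$ contains elements with $\beta\notin K$. If $S$ is geometrically rational, such elements are Jonqui\`eres twists \cite{CD}.

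Assume that $S$ is not rational over $K$. Then there are two cases.
\begin{enumerate}[(I)]
\item The curve $C$ has positive genus. Then $\pi$ is unique, $J_\pi=\Bir(S)$, and $J_\pi/N_\pi$ is virtually abelian.
\item We have $C\simeq\p^1$. Then $Q$ has no $F$-point. By Section~\ref{models}, a relatively minimal model has at least four singular geometric fibres. They lie over the ramification points of the Brauer class of $Q$, which are permuted by $J_\pi$. So $J_\pi/N_\pi$ is finite.
\end{enumerate}

\begin{lem}\label{rational}
If $S$ is rational over $K$, then $S'$ is rational over $K'$ and $K\simeq K'$.
\end{lem}
\begin{proof}
If $S'$ were of type (I), the infinite simple group $\varphi(\PSL_3(\Q))$ would embed in $\PGL_2$ of a field. This is impossible, since it contains the integral Heisenberg group. So $S'$ is geometrically rational.

Let $u(x,y)=(x,y+1)$. By (D5), $\varphi(u)$ has the same form over $\bar K'$. Its field of invariants defines a conic bundle structure on $S'$, and $\varphi(u)$ is a unipotent automorphism of the generic fibre. This fibre therefore has a rational point. Hence $S'$ is rational, and $\varphi(u)$ is given by $(x,y+1)$ in suitable coordinates over $K'$. The centralizer of $u$ is $K(x)\rtimes\PGL_2(K)$, and its largest abelian normal subgroup is $K(x)$. It follows that $\PGL_2(K)\simeq\PGL_2(K')$, so $K\simeq K'$.
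\end{proof}

From now on, $S$ and $S'$ are of type (I) or (II).

\begin{lem}\label{twist}
Let $S$ be of type (II), and let $g\in\Bir(S)$ be an element of infinite order whose centralizer contains an abelian group of infinite rank. Then a positive power of $g$ commutes with a Jonqui\`eres twist.
\end{lem}
\begin{proof}
By (D2), we may assume that $g$ is elliptic. By (D4), a power $g^k$ lies in $\Aut^\circ$ of a model of $S$. The minimal model program is equivariant for connected groups, so we may take this model to be minimal. It is not rational, so its canonical class has square at most $4$. Del Pezzo surfaces of degree at most $4$ have finite automorphism groups. So the model is a conic bundle $\pi$ with at least four singular geometric fibres, and $g^k\in N_\pi$. The generic fibre has no rational point, hence $g^k$ is not unipotent. Its centralizer $L^*/F^*$ contains a Jonqui\`eres twist.
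\end{proof}

\begin{lem}\label{match}
For every conic bundle structure $\pi$ on $S$, there is a conic bundle structure $\pi'$ on $S'$ such that $\varphi(J_\pi)=J_{\pi'}$.
\end{lem}
\begin{proof}
We first find $\pi'$ with $\varphi(J_\pi)\subset J_{\pi'}$. This is clear if $S'$ is of type (I), so let $S'$ be of type (II).

Choose $g\in N_\pi$ with $\beta(g)\notin K$. For every $k\geq1$, the function $\beta(g^k)$ is a non-constant polynomial in $\beta(g)$. The centralizer of $g^k$ lies in $J_\pi$: this is clear for type (I) and follows from (D1) for type (II). Its image in $\Aut(C)$ fixes $\beta(g^k)$ and is therefore finite. By Lemma~\ref{twist}, some $\varphi(g^k)$ commutes with a Jonqui\`eres twist. A power of this twist then lies in $\varphi(N_\pi)$.

By (D2), $\varphi(N_\pi)$ contains no loxodromic element. By (D1) and (D3), it preserves exactly one fibration $\pi'$, which is a conic bundle structure over $K'$. As $\varphi(J_\pi)$ normalizes $\varphi(N_\pi)$, it is contained in $J_{\pi'}$.

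By symmetry, $J_\pi\subset\varphi^{-1}(J_{\pi'})\subset J_{\pi''}$ for some conic bundle structure $\pi''$ on $S$. Since $g$ preserves only one such structure, $\pi''=\pi$.
\end{proof}

\begin{prop}\label{conicbundles}
Let $S$ and $S'$ be birational to conic bundles over $K$ and $K'$. If $\Bir(S)\simeq\Bir(S')$, then $K(S)\simeq K'(S')$.
\end{prop}
\begin{proof}
By Lemmas~\ref{rational} and~\ref{match}, we may assume that neither surface is rational and that $\varphi(J_\pi)=J_{\pi'}$. An involution of $N_\pi$ has a solvable centralizer in $N_\pi$, hence a virtually solvable centralizer in $J_\pi$. An involution $j\in J_\pi\setminus N_\pi$ descends $Q$ to a conic $Q_0$ over the fixed field $F^j$. Its centralizer contains $\Aut(Q_0)$, which is not virtually solvable. As $N_\pi$ is generated by involutions, we get $\varphi(N_\pi)=N_{\pi'}$. By Lemma~\ref{conics}, the fields $K(S)=F(Q)$ and $K'(S')=F'(Q')$ are isomorphic.
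\end{proof}

\section{Proofs of the main theorems}

\subsection{Minimal cubic surfaces}

\begin{proof}[Proof of Theorem~\ref{cubic}]
We may assume that $S'$ is in the list of Section~\ref{models}. Case (1) is excluded by Lemma~\ref{notaut}. In cases (2) and (3), $\Bir(S')$ is virtually free, and in case (5) it contains $\Z^3$. These cases are excluded by Lemma~\ref{cat}(d) and (e). So $S'$ is a minimal cubic surface. Proposition~\ref{recover} and Theorem~\ref{collin} now give $S'\simeq S^\tau$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{complex}]
By Theorem~\ref{cubic}, the fields $\C(X_1)$ and $\C(X_2)$ are isomorphic. An isomorphism preserves $\C$, because $\C$ is the set of elements that have roots of every order.
\end{proof}

\subsection{Arbitrary surfaces}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that $S$ and $S'$ are in the list of Section~\ref{models}.

(a) By Theorem~\ref{cubic}, we may assume that $S$ is a conic bundle. The group $N_\pi$ contains an abelian group of infinite rank, so $S'$ is not in case (2), (3) or (4). Being Zariski dense in $\PGL_2$, the group $N_\pi$ has no non-trivial virtually abelian normal subgroup. In case (1) it would therefore embed in some $\GL_n(\Z)$. This is impossible, as the abelian subgroups of $\GL_n(\Z)$ are finitely generated. So $S'$ is a conic bundle, and Proposition~\ref{conicbundles} applies.

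(b) Now $S$ is in case (1), (2) or (3), and $S_{K(t)}$ is in the same case. The automorphism scheme of $S$ contains no rational curve, so $\Aut(S)=\Aut(S_{K(t)})$. This settles cases (1) and (2).

In case (3), it remains to see that $U(K)$ and $U(K(t))$ are isomorphic as $\Aut(S)$-sets. If they are not equal, there is a non-constant rational map $\p^1\dashrightarrow U$ over $K$. The image of any such map lies in $|-mK_S|$ for some $m\geq1$. It has positive arithmetic genus and is therefore singular. Fixed loci of automorphisms of finite order are smooth, so no non-trivial automorphism fixes this curve pointwise. Hence the two sets have the same points with non-trivial stabilizer, and both have exactly $|K|$ free orbits.
\end{proof}

\subsection{Examples}

\begin{exa}\label{ex-diag}
For a prime number $a$, let $S_a$ be the surface $x^3+y^3+z^3=aw^3$ over $\Q$. It contains the point $(1:-1:0:0)$, and it is minimal by Segre's criterion \cite{Ma86}. Its $27$ lines generate the field $\Q(\sqrt{-3},\sqrt[3]{a})$, so the surfaces $S_a$ are pairwise non-isomorphic. By Theorem~\ref{cubic}, so are the countable groups $\Bir(S_a)$. Moreover, none of them is the group of a surface over a field other than $\Q$.
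\end{exa}

The last example shows that Theorem~\ref{main}(a) cannot be strengthened to include $K\simeq K'$.

\begin{exa}\label{ex-field}
Let $C_1$ and $C_2$ be curves over $\Q$ of different genera $\geq3$, with rational points and without non-trivial geometric automorphisms. Let $S$ be $C_1\times\p^1$ over $K=\Q(C_2)$, and let $S'$ be $C_2\times\p^1$ over $K'=\Q(C_1)$. Then $\Bir(S)$ and $\Bir(S')$ are both equal to $\PGL_2(\Q(C_1\times C_2))$, while $K$ and $K'$ are not isomorphic.
\end{exa}

\end{document}
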